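\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Rs}{\mathcal{R}^{*}}
\DeclareMathOperator{\tr}{tr}

\title{A Short Proof of a Restriction Estimate for the 3-d Paraboloid over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the extension operator for the 3-d paraboloid maps $L^2$ to $L^{10/3}$, with norm at most $2^{3/10}$, over every finite field in which $-1$ is not a square. This gives Lewko's $L^2\to L^{18/5-\delta}$ theorem with $\delta=4/15$. The proof is self-contained and uses only orthogonality of characters, linear algebra and H\"older's inequality.
\end{abstract}

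{\renewcommand{\thefootnote}{}\footnotetext{2020 Mathematics Subject Classification. 42B10, 42B20}}

\section{Introduction}

The restriction problem concerns the $L^r$ norms of functions whose frequencies lie on a curved hypersurface in $\mathbb{R}^n$, such as the sphere or the paraboloid. Its study over finite fields began with Mockenhaupt and Tao \cite{MT}, whose notation we adopt.

Let $\F$ be a field with $q$ elements and let $e(\cdot)$ be a nontrivial additive character of $\F$. We give $\F^3$ the counting measure $dx$, and we give the paraboloid $\mathcal{P}=\{(\xi,\xi\cdot\xi):\xi\in\F^2\}$ the uniform probability measure $d\sigma$. A function $f:\mathcal{P}\to\mathbb{C}$ is regarded as a function of $\xi\in\F^2$, and its extension is
\[
(fd\sigma)^{\vee}(x,t)=\frac{1}{q^2}\sum_{\xi\in\F^2}f(\xi)\,e(x\cdot\xi+t\,\xi\cdot\xi),\qquad (x,t)\in\F^2\times\F .
\]
We write $\Rs(2\to r)$ for the least constant such that
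\[
\|(fd\sigma)^{\vee}\|_{L^r(\F^3,dx)}\le \Rs(2\to r)\,\|f\|_{L^2(\mathcal{P},d\sigma)}
\]
for all $f$. The problem is to decide when $\Rs(2\to r)\ll1$, that is, when this constant is bounded independently of $\F$.

In odd characteristic the Stein--Tomas argument gives the range $r\ge4$, which is sharp if $-1$ is a square. If $-1$ is not a square, the conjectured range is $r\ge3$. In that case Mockenhaupt and Tao obtained $r>\frac{18}{5}$, and the endpoint can be found in \cite{LL}. The main theorem of Lewko's paper \cite[Theorem 1]{L} states that $\Rs(2\to\frac{18}{5}-\delta)\ll1$ in all such fields, for an unspecified $\delta>0$. We give a short proof of the following stronger statement.

\begin{theorem}\label{thm:main}
If $-1$ is not a square in the finite field $\F$, then
\[
\Rs(2\to r)\le 2^{3/10}\qquad\text{for all } r\ge\tfrac{10}{3}.
\]
\end{theorem}

Thus one may take $\delta=\frac{4}{15}$. Theorem \ref{thm:main} also contains the prime field results of \cite{L}. These derive the range $r>\frac{12-2\alpha}{4-\alpha}$ from a bound $O(N^{\alpha})$ for the incidences between $N$ points and $N$ lines. Since $\frac{12-2\alpha}{4-\alpha}\ge\frac{10}{3}$ for $1\le\alpha<4$, the incidence hypothesis is no longer needed.

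The proof in \cite{L} rests on a version of the Bourgain--Katz--Tao incidence theorem \cite{BKT}, and hence on the sum-product and Balog--Szemer\'edi--Gowers theorems. In prime fields, better incidence bounds led to the exponents $\frac{68}{19}$ \cite{SZ}, $\frac{32}{9}$ \cite{RS}, $\frac{188}{53}$ \cite{Lrect} and $\frac{176}{51}$ \cite{Lbil2}. Most recently Lewko \cite{LST} reached $r>\frac{10}{3}$ in prime fields by proving a sharp Szemer\'edi--Trotter theorem; see also the independent work of Miao and Xie \cite{MX}. To our knowledge, Theorem \ref{thm:main} is new at the endpoint in prime fields, and for $\frac{10}{3}\le r\le\frac{32}{9}$ in general.

The closest earlier work, and the simplest previous proof of \cite[Theorem 1]{L} that we know, is Lewko's bilinear argument \cite{Lbil}, which gives $r>\frac{32}{9}$ without assuming that $q$ is prime. As in \cite{MT}, one evaluates $(d\sigma)^{\vee}$ by Gauss sums and estimates $\|g*(d\sigma)^{\vee}\|_4$ by cutting $g$ into horizontal slices. Each slice is then decomposed according to its rich lines, and a count of rectangles is balanced against a count of trapezoids. The resulting bound is combined with others, according to the size of the support of $g$, through dyadic pigeonholing and an $\epsilon$-removal lemma.

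We too estimate $\|g*(d\sigma)^{\vee}\|_4$, but we need none of these steps. Each pair of perpendicular axes in $\F^2$ turns $f$ into a $q\times q$ matrix, and the operator norms of these matrices control $\|(fd\sigma)^{\vee}\|_4$ (Section \ref{sec:L4}). An operator norm is computed by testing against product functions, and for these the paraboloid splits into two parabolas (Section \ref{sec:parabola}). Applying the resulting inequality once, to a maximizer, proves the theorem (Section \ref{sec:proof}).

Several ingredients are known, although we prove everything that we use. The $L^4$ estimate for the parabola is from \cite{MT}, and the description of the fourth moment by rectangles is used in \cite{RS,Lrect}. The idea that the interaction of different slices is governed by pairs of points on parallel lines is due to Lewko \cite{Lbil,Lbil2}. In Euclidean space, Planchon and Vega \cite{PV} analyze $L^4$-type quantities one direction at a time, and the good behavior of the extension operator on product functions is well known (see \cite{MO} and the references there). The Euler--Lagrange equation for a maximizer is a standard tool of sharp restriction theory \cite{FO}. A different variational argument was recently used for decoupling in \cite{OR}. What appears to be new here is Proposition \ref{prop:key}, together with its application to a maximizer.

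\section{The $L^4$ identity}\label{sec:L4}

From now on $-1$ is not a square in $\F$. In particular, $q$ is odd. All norms $\|\cdot\|_p$ and inner products are taken with respect to counting measure. For $n\in\{1,2\}$ and $f:\F^n\to\mathbb{C}$, put
\[
E_nf(x,t)=q^{-n/2}\sum_{\xi\in\F^n}f(\xi)\,e(x\cdot\xi+t\,\xi\cdot\xi),\qquad (x,t)\in\F^n\times\F,
\]
and write $E=E_2$. Since $(fd\sigma)^{\vee}=q^{-1}Ef$ and $\|f\|_{L^2(\mathcal{P},d\sigma)}=q^{-1}\|f\|_2$, the constant $\Rs(2\to r)$ is the norm of $E:\ell^2\to\ell^r$. By Plancherel's theorem,
\begin{equation}\label{eq:mass}
\sum_{x\in\F^2}|Ef(x,t)|^2=\|f\|_2^2\qquad\text{for each }t\in\F .
\end{equation}

Now expand $\|E_nf\|_4^4$. The sum over $x$ forces the four frequencies to have the form $\xi$, $\xi+h$, $\xi+h+k$, $\xi+k$. The remaining phase is $e(2t\,h\cdot k)$, so the sum over $t$ forces $h\cdot k=0$. Therefore
\begin{equation}\label{eq:L4}
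\|E_nf\|_4^4=q^{1-n}\sum_{\substack{\xi,h,k\in\F^n\\ h\cdot k=0}}f(\xi)\,\overline{f(\xi+h)}\,f(\xi+h+k)\,\overline{f(\xi+k)} .
\end{equation}
When $n=1$ the constraint says that $h=0$ or $k=0$. This gives the estimate for the parabola: for every $a:\F\to\mathbb{C}$,
\begin{equation}\label{eq:parabola}
\|E_1a\|_4^4=2\|a\|_2^4-\|a\|_4^4\le2\|a\|_2^4 .
\end{equation}

When $n=2$ we sort the terms of \eqref{eq:L4} by direction. Let $D$ consist of one nonzero vector from each of the $q+1$ lines through the origin in $\F^2$. For $v=(v_1,v_2)\in D$ put $v^{\perp}=(-v_2,v_1)$. Because $-1$ is not a square,
\[
\det(v,v^{\perp})=v\cdot v=v^{\perp}\cdot v^{\perp}\neq0 ,
\]
so $v,v^{\perp}$ is an orthogonal basis of $\F^2$. Given $f:\F^2\to\mathbb{C}$, let $M_v=M_v(f)$ be the $q\times q$ matrix with entries
\[
M_v(\alpha,\beta)=f(\alpha v+\beta v^{\perp}),\qquad \alpha,\beta\in\F,
\]
and let $\|M_v\|$ be its operator norm on $\ell^2(\F)$.

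\begin{lemma}\label{lem:matrix}
For every $f:\F^2\to\mathbb{C}$,
\[
\|Ef\|_4^4\le\|f\|_2^2\cdot\frac1q\sum_{v\in D}\|M_v\|^2 .
\]
\end{lemma}

\begin{proof}
The terms of the sum in \eqref{eq:L4} with $(h,k)\in\F v\times\F v^{\perp}$ add up to
\[
\sum_{\alpha,\alpha',\beta,\beta'\in\F}M_v(\alpha,\beta)\,\overline{M_v(\alpha',\beta)}\,M_v(\alpha',\beta')\,\overline{M_v(\alpha,\beta')}=\tr\big((M_vM_v^*)^2\big).
\]
A pair $(h,k)\ne(0,0)$ with $h\cdot k=0$ lies in $\F v\times\F v^{\perp}$ for exactly one $v\in D$. The pair $(0,0)$, whose terms add up to $\|f\|_4^4$, lies in all $q+1$ of these sets. Hence
\[
\|Ef\|_4^4=\frac1q\sum_{v\in D}\tr\big((M_vM_v^*)^2\big)-\|f\|_4^4 .
\]
The eigenvalues of $M_vM_v^*$ lie in $[0,\|M_v\|^2]$ and have sum $\|f\|_2^2$. The sum of their squares is therefore at most $\|M_v\|^2\|f\|_2^2$.
\end{proof}

\section{Reduction to the parabola}\label{sec:parabola}

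Let $E^*$ be the adjoint of $E$, so that $EE^*g=g*(d\sigma)^{\vee}$. The following is our main estimate.

\begin{proposition}\label{prop:key}
For every $g:\F^2\times\F\to\mathbb{C}$,
\[
\|EE^*g\|_4^4\le2\,\|E^*g\|_2^2\,\Big(\|g\|_2^2+\frac1q\sum_{t\in\F}\|g(\cdot,t)\|_1^2\Big).
\]
\end{proposition}

\begin{proof}
Let $f=E^*g$ and $M_v=M_v(f)$. For nonzero $w\in\F^2$, denote the sums of $|g|$ along the horizontal lines perpendicular to $w$ by
\[
G_w(y,t)=\sum_{x:\ x\cdot w=y}|g(x,t)|,\qquad y,t\in\F .
\]

Fix $v\in D$ and put $c=v\cdot v\ne0$. By the definition of the operator norm, there are unit vectors $a,b\in\ell^2(\F)$ such that $\|M_v\|=|\langle f,\phi\rangle|$, where $\phi(\alpha v+\beta v^{\perp})=a(\alpha)b(\beta)$. For $\xi=\alpha v+\beta v^{\perp}$ we have $\xi\cdot\xi=c\alpha^2+c\beta^2$, and so
\[
E\phi(x,t)=E_1a(x\cdot v,ct)\;E_1b(x\cdot v^{\perp},ct).
\]
Since $\langle f,\phi\rangle=\langle g,E\phi\rangle$, the Cauchy--Schwarz inequality with weight $|g|$ gives
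\[
\|M_v\|^2\le\Big(\sum_{y,t\in\F}G_v(y,t)\,|E_1a(y,ct)|^2\Big)\Big(\sum_{y,t\in\F}G_{v^{\perp}}(y,t)\,|E_1b(y,ct)|^2\Big).
\]
We apply Cauchy--Schwarz to each factor, noting that $t\mapsto ct$ permutes $\F$, and then use \eqref{eq:parabola}:
\begin{equation}\label{eq:op}
\|M_v\|^2\le\|G_v\|_2\|E_1a\|_4^2\cdot\|G_{v^{\perp}}\|_2\|E_1b\|_4^2\le2\|G_v\|_2\|G_{v^{\perp}}\|_2\le\|G_v\|_2^2+\|G_{v^{\perp}}\|_2^2 .
\end{equation}

It remains to sum over directions. The equation $x\cdot v=x'\cdot v$ holds for exactly one $v\in D$ if $x\ne x'$, and for all $q+1$ if $x=x'$. Expanding the square, we get
\[
\sum_{v\in D}\|G_v\|_2^2=q\|g\|_2^2+\sum_{t\in\F}\|g(\cdot,t)\|_1^2 .
\]
The same identity holds for $G_{v^{\perp}}$, since $v^{\perp}$ also runs through each direction once. Inserting \eqref{eq:op} into Lemma \ref{lem:matrix} now proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

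As $\ell^r$ norms decrease with $r$, it is enough to treat $r=\frac{10}{3}$. By compactness, some $f$ maximizes $\|Ef\|_{10/3}$ on the unit sphere of $\ell^2(\F^2)$. Put
\[
u=Ef,\qquad g=|u|^{4/3}u,\qquad \Lambda=\|u\|_{10/3}^{10/3},\qquad S=\|u\|_4^4 .
\]
By \eqref{eq:mass}, both $\Lambda$ and $S$ are positive. Since $\Rs(2\to\frac{10}{3})=\Lambda^{3/10}$, we must show that $\Lambda\le2$.

For every unit vector $\phi\in\ell^2(\F^2)$, H\"older's inequality and the maximality of $f$ give
\[
|\langle E^*g,\phi\rangle|\le\|g\|_{10/7}\|E\phi\|_{10/3}\le\Lambda^{7/10}\Lambda^{3/10}=\Lambda .
\]
Thus $\|E^*g\|_2\le\Lambda$, while $\langle E^*g,f\rangle=\langle g,u\rangle=\Lambda$. By the equality case of Cauchy--Schwarz we obtain the Euler--Lagrange equation $E^*g=\Lambda f$. Hence $EE^*g=\Lambda u$, and Proposition \ref{prop:key}, divided by $\Lambda^2$, reads
\begin{equation}\label{eq:main}
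\Lambda^2S\le2\Big(\|g\|_2^2+\frac1q\sum_{t\in\F}\|g(\cdot,t)\|_1^2\Big).
\end{equation}

We compare both terms on the right with $S$. By \eqref{eq:mass}, $|u(\cdot,t)|^2$ is a probability distribution on $\F^2$ for each $t$. In particular $|u|\le1$, so
\[
\|g\|_2^2=\sum_{x,t}|u(x,t)|^{14/3}\le S .
\]
Next let $S_t=\sum_x|u(x,t)|^4$. Jensen's inequality for this distribution gives $\sum_x|u(x,t)|^{2+2\theta}\le S_t^{\theta}$ for $0<\theta\le1$. Taking $\theta=\frac16$ and $\theta=\frac23$, and using concavity once more in $t$, we find that
\[
\frac1q\sum_{t}\|g(\cdot,t)\|_1^2\le\frac1q\sum_tS_t^{1/3}\le\Big(\frac Sq\Big)^{1/3}
\qquad\text{and}\qquad
\Lambda\le\sum_tS_t^{2/3}\le q\Big(\frac Sq\Big)^{2/3}.
\]
The product of the two right-hand sides is $S$, so $\frac1q\sum_t\|g(\cdot,t)\|_1^2\le S/\Lambda$. Substituting into \eqref{eq:main} and cancelling $S$, we arrive at
\[
\Lambda^2\le2+\frac{2}{\Lambda}.
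\]
This is false for $\Lambda\ge2$, and the theorem follows. \qed

\begin{remark}
If the term $\frac1q\sum_t\|g(\cdot,t)\|_1^2$ were absent from Proposition \ref{prop:key}, the same argument with $g=|u|u$ would reach the conjectured exponent $r=3$. However, this term cannot be dropped. Take $f\equiv q^{-1}$ and $g=Ef$. Then $g(0,0)=1$, and $E^*g=qf$ by \eqref{eq:mass}. Hence $\|EE^*g\|_4^4\ge q^4$, whereas $\|E^*g\|_2^2\|g\|_2^2=q^3$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BKT}
J. Bourgain, N. Katz and T. Tao, A sum-product estimate in finite fields, and applications. Geom. Funct. Anal. 14 (2004), 27--57.

\bibitem{FO}
D. Foschi and D. Oliveira e Silva, Some recent progress on sharp Fourier restriction theory. Anal. Math. 43 (2017), 241--265.

\bibitem{LL}
A. Lewko and M. Lewko, Endpoint restriction estimates for the paraboloid over finite fields. Proc. Amer. Math. Soc. 140 (2012), 2013--2028.

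\bibitem{L}
M. Lewko, New restriction estimates for the 3-d paraboloid over finite fields. Adv. Math. 270 (2015), 457--479. arXiv:1302.6664.

\bibitem{Lrect}
M. Lewko, Counting rectangles and an improved restriction estimate for the paraboloid in $F_p^3$. Proc. Amer. Math. Soc. 148 (2020), 1535--1543.

\bibitem{Lbil}
M. Lewko, A bilinear approach to the finite field restriction problem. arXiv:2408.03514 (revised version, with erratum).

\bibitem{Lbil2}
M. Lewko, A bilinear approach to the finite field restriction problem, II. arXiv:2606.22882.

\bibitem{LST}
M. Lewko, A Szemer\'edi--Trotter theorem in arbitrary fields. arXiv:2609.27023.

\bibitem{MX}
C. Miao and R. Xie, The Szemer\'edi--Trotter estimate in finite field with its applications. arXiv:2609.35190.

\bibitem{MT}
G. Mockenhaupt and T. Tao, Restriction and Kakeya phenomena for finite fields. Duke Math. J. 121 (2004), 35--74.

\bibitem{MO}
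C. Muscalu and I. Oliveira, A new approach to the Fourier extension problem for the paraboloid. Anal. PDE 17 (2024). arXiv:2110.12482.

\bibitem{OR}
I. Oliveira and J. Ramos, An elementary proof of sharp $\ell^2$ decoupling for the paraboloid in $\mathbb{R}^3$. arXiv:2612.38022.

\bibitem{PV}
F. Planchon and L. Vega, Bilinear virial identities and applications. Ann. Sci. \'Ec. Norm. Sup\'er. (4) 42 (2009), 261--290.

\bibitem{RS}
M. Rudnev and I. Shkredov, On the restriction problem for discrete paraboloid in lower dimension. Adv. Math. 339 (2018), 657--671.

\bibitem{SZ}
S. Stevens and F. de Zeeuw, An improved point-line incidence bound over arbitrary fields. Bull. Lond. Math. Soc. 49 (2017), 842--858.

\end{thebibliography}
\end{document}
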